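\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\si}{\Sigma}
\newcommand{\pa}{\partial}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Eigenvalue problems and uniqueness of Lawson surfaces]{Eigenvalue problems and uniqueness of Lawson surfaces with reflection symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

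\begin{abstract}
We prove that, up to isometry, the hemisphere of $\Sp^3$ contains exactly one embedded free boundary minimal surface of genus zero with three boundary components. Equivalently, a closed embedded minimal surface of genus two in $\Sp^3$ which is invariant under one reflection, and meets the mirror in more than one curve, is the Lawson surface $\xi_{2,1}$. For every genus $\gamma\geq2$ we characterize $\xi_{\gamma,1}$ by two reflections, and we show that it is the unique maximizer of the normalized first eigenvalue among metrics with these two symmetries.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed orientable surface. For a metric $g$ on $M$, write $\lambda_1(g)$ for the least positive eigenvalue of $-\Delta_g$ and $|M|_g$ for the area. The product $\lambda_1(g)|M|_g$ is bounded in terms of the genus \cite{He,YY}, and Nadirashvili \cite{N} showed that a metric at which it is largest comes from a minimal immersion into a round sphere by first eigenfunctions. The search for sharp bounds thus leads to uniqueness problems for minimal surfaces. The model result is due to Montiel-Ros \cite{MR}: the Clifford torus is the only minimal torus immersed in $\Sp^3$ by first eigenfunctions. Brendle \cite{Br} later proved that it is the only embedded one.

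Fraser-Schoen \cite{FS} developed the parallel theory for free boundary minimal surfaces in the Euclidean ball. Lima-Menezes \cite{LM} carried it to the geodesic balls $\mathbb{B}^n(r)\subset\Sp^n$, $r<\pi/2$, where they proved that an annulus immersed by first eigenfunctions is rotational. Parise-Zhu \cite{PZ} recently removed the spectral hypothesis for embedded annuli in three-dimensional Euclidean balls and spherical caps, including the hemisphere $\mathbb{B}^3(\pi/2)$. Chodosh-Gianocca \cite{CG} verified that hypothesis for all embedded free boundary minimal surfaces of genus zero in the Euclidean three-ball.

These uniqueness theorems concern tori and annuli. Their conformal structures have a continuous symmetry, and the surface is shown to inherit it. The next cases, closed surfaces of genus two and pairs of pants, have no such symmetry, and the known examples are not given by formulas. It is a well-known open problem whether the surface $\xi_{2,1}$ of Lawson \cite{La} is the only embedded minimal surface of genus two in $\Sp^3$. In this paper we solve the uniqueness problem for pairs of pants in the hemisphere, as a consequence of results that hold in every genus.

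Write points of $\Sp^3\subset\R^2\times\R^2$ as $(u,v)=(u_1,u_2,v_1,v_2)$. Let $\tau_k$ be the reflection that changes the sign of $v_k$, and let $G=\langle\tau_1,\tau_2\rangle$, a group of order four. In a suitable position, the Lawson surface $\xi_{\gamma,1}$ of genus $\gamma$ is $G$-invariant and meets the circle $\{v=0\}$ in $2\gamma+2$ points (see \cite{La,KW2}). Our first result is a sharp eigenvalue bound.

\begin{thmA}
Let $\gamma\geq 2$, and let $g$ be any $G$-invariant metric on the surface $M=\xi_{\gamma,1}$. Then
\[
\lambda_1(g)|M|_g\leq 2\,|\xi_{\gamma,1}|,
\]
with equality if, and only if, $(M,g)$ is homothetic to the Lawson surface.
\end{thmA}

The proof shows that no other minimal immersion by first eigenfunctions has these symmetries. This gives a uniqueness theorem with no spectral hypothesis.

\begin{thmB}
Let $\si\subset\Sp^3$ be a closed embedded minimal surface of genus $\gamma\geq2$. Suppose that $\si$ is invariant under the reflections in two orthogonal great spheres, and that it meets their common circle in $2\gamma+2$ points. Then $\si$ is congruent to $\xi_{\gamma,1}$.
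\end{thmB}

The condition on the number of points says that the two mirrors cut $\si$ into four disks. In genus two, the second reflection is supplied by the hyperelliptic involution.

\begin{thmC}
Every properly embedded free boundary minimal surface in $\mathbb{B}^3(\pi/2)$ of genus zero with three boundary components is congruent to $\xi_{2,1}\cap\{v_1\geq0\}$. Equivalently, if a closed embedded minimal surface of genus two in $\Sp^3$ is invariant under a reflection and meets the mirror in more than one curve, then it is congruent to $\xi_{2,1}$.
\end{thmC}

The earlier characterizations of Lawson surfaces that we know of require large symmetry groups. Kapouleas-Wiygul \cite{KW1} proved that these surfaces are determined by their genus and their symmetries. Kusner-L\"u-Wang \cite{KLW} treated certain subgroups, whose order still grows with the genus, and Espinar-P\'erez \cite{EP} characterized $\xi_{2,1}$ by a group of order $16$. Theorem B uses a group of order four in every genus, and Theorem C a group of order two. A Euclidean relative of Theorem B is the characterization of Scherk's singly periodic surfaces by Meeks-Wolf \cite{MW}. Equivariant optimization of $\lambda_1$ was used by Karpukhin-Kusner-McGrath-Stern \cite{KKMS} to construct minimal surfaces, and Theorem A identifies the maximizer for the action above.

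We argue by a mountain pass. First, every minimal immersion by first eigenfunctions with our symmetries has $2\gamma+1$ independent $G$-invariant directions of instability. We build them from stream coordinates, a tool introduced for the position vector of an annulus in \cite{PZ}, which we apply to the Gauss map. For $\xi_{\gamma,1}$ itself, the index was computed in \cite{KW2} using all its symmetries. The number $2\gamma+1$ is exactly the number of conformal moduli plus two parameters for the center of mass, and it follows that each such immersion is a strict local maximum of $\lambda_1(g)|M|_g$. Two of them would then produce a third one which is not a strict local maximum. The main difficulty in this last step is that the metrics could concentrate or degenerate conformally. We exclude both by one inequality for positive harmonic functions (Lemma \ref{lem:mass}).

The construction of the unstable directions uses a Neumann condition which the Gauss map satisfies only for $r=\pi/2$. We do not treat pairs of pants in smaller caps or in the Euclidean ball.

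The paper has the following structure. Section 2 sets up the eigenvalue problem. In Section 3 we show that the embedded surfaces under consideration have $\lambda_1=2$. Section 4 contains the index bound and local maximality, and Section 5 the compactness results. We prove Theorem A in Section 6, and Theorems B and C in Section 7.

\section{The eigenvalue problem with two reflections}

Fix $\gamma\geq2$ and put $n=2\gamma+2$. Let $D$ be a closed disk with $n$ marked boundary points, called \emph{vertices}, and label its sides $1$ and $2$ alternately. Gluing four copies of $D$ gives a closed surface $M$ of genus $\gamma$ with an action of $G$, in which $\tau_k$ fixes the sides labelled $k$. The fixed curves of $\tau_k$ cut $M$ into two planar halves, and we call $M_k$ the one containing $D$. The quotient $S=M/\langle\tau_1\tau_2\rangle$ is a sphere.

A $G$-invariant conformal structure on $M$ gives a coordinate $z$ on $S$, unique up to $PSL(2,\R)$, in which $D$ is the closed upper half-plane. The vertices become cyclically ordered points $w_1,\ldots,w_n\in\R\cup\{\infty\}$, and $M$ is the double cover of $S$ branched at them. Let $\cT$ be the space of such configurations modulo $PSL(2,\R)$. Taking $w_n=\infty$, the logarithms of the ratios of the gaps $w_{j+1}-w_j$ identify $\cT$ with $\R^{2\gamma-1}$.

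We fix a smooth family $h_s$, $s\in\cT$, of $G$-invariant metrics representing these structures, all with the same area form $dA$. For each $G$-invariant metric $g$ there are a unique $s\in\cT$ and a unique equivariant diffeomorphism $f$, preserving $D$ and each vertex, such that $f^*g$ is conformal to $h_s$. Both vary smoothly in smooth families of metrics \cite{EE,Tr}. For a vector-valued map $x$ we write
\[
E(x,s)=\int_M|dx|^2_{h_s}\,dA .
\]

Let $\cV$ be the affine space of $G$-invariant functions $V\in L^2(M)$ with $\int_M V\,dA=1$. No sign is imposed on $V$. For $(s,V)\in\cT\times\cV$, define
\begin{equation}\label{eq:J}
J(s,V)=\sup\left\{\int_M Vf^2\,dA-\Big(\int_M Vf\,dA\Big)^2;\ f\in H^1(M),\ E(f,s)=1\right\}.
\end{equation}
Then $J>0$. For $V>0$ and $g=Vh_s$ we have $|M|_g=1$ and $J(s,V)=1/\lambda_1(g)$, so our aim is to minimize $J$.

We will use two standard facts several times.
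\begin{enumerate}
\item[(F1)] On a surface of genus zero, a nonzero solution $f$ of a Schr\"odinger equation for which $\{f>0\}$ and $\{f<0\}$ are connected has no interior point with $f=0$ and $df=0$. Indeed, at least four sectors of alternating sign meet at such a point \cite{Ch}, which contradicts the Jordan curve theorem.
\item[(F2)] If the least positive eigenvalue of $-\Delta f=\lambda Uf$, $U\geq0$, is $1$, then there are no two functions with disjoint supports that both satisfy $\int|df|^2<\int Uf^2$. Also, $\int_M U\,dA\leq8\pi(\gamma+1)$ by \cite{YY}.
\end{enumerate}

\begin{lemma}\label{lem:space}
Let $U\geq0$ be smooth, $G$-invariant and positive almost everywhere. The first eigenspace of $-\Delta_{h_s}f=\lambda Uf$ is spanned by at most two $G$-invariant functions and, for each $k=1,2$, at most one function which is odd under $\tau_k$, even under the other reflection, and positive in the interior of $M_k$.
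\end{lemma}

\begin{proof}
Decompose the eigenspace according to parity. By Courant's theorem, each first eigenfunction has two nodal domains. Hence none is odd under both reflections, and one that is odd under $\tau_k$ has a sign in $M_k$ and is unique up to scale. A $G$-invariant eigenfunction descends to $S$, where (F1) applies away from the vertices. If there were three independent ones, a combination would have vanishing value and tangential derivative at a point of an open side. Its normal derivative vanishes by symmetry, a contradiction.
\end{proof}

A \emph{first eigenmap} for $s\in\cT$ is a nonconstant $G$-equivariant harmonic map
\[
x=(u,v):(M,h_s)\to\Sp^3
\]
such that $v_1,v_2\geq0$ on $D$ and the least positive eigenvalue of $-\Delta f=\lambda|dx|^2f$ is $1$. It determines the point
\[
P(x)=\big(s,|dx|^2/E(x,s)\big)\in\cT\times\cV,\qquad J(P(x))=1/E(x,s).
\]
We call $x$ \emph{conformal} if it is weakly conformal.

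For any smooth equivariant map $x:M\to\R^4$, the Hopf differential $H\,dz^2$, where $H=4\,x_z\cdot x_z$, descends to $S$. Since $\sqrt{z-w_j}$ is a coordinate on $M$, at a finite vertex the limit
\[
\alpha_j=\lim_{z\to w_j}(z-w_j)H(z)
\]
exists. It is real, and it depends only on $dv$ at that vertex of $M$, because $du$ vanishes there by symmetry. If $x$ is harmonic, then $H$ is holomorphic off the vertices, and
\begin{equation}\label{eq:res}
H=\sum_j\frac{\alpha_j}{z-w_j},\qquad \frac{\pa E(x,s)}{\pa w_j}=4\pi\alpha_j ,
\end{equation}
where $j$ runs over the finite vertices. To check the second formula, transport $x$ by a vector field $Y$ on $S$ which commutes with conjugation, equals $1$ near $w_j$ and vanishes near the other vertices. The energy on $S$ changes at the rate $-2\,\mathrm{Re}\int H\,\pa_{\bar z}Y=2\pi\alpha_j$. Since $x$ is harmonic, this rate does not depend on how $x$ is transported.

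\section{Free boundary minimal surfaces of genus zero in the hemisphere}

A properly embedded free boundary minimal surface in the hemisphere doubles, by Schwarz reflection, to a closed embedded minimal surface. Conversely, a closed embedded minimal surface of positive genus which is invariant under a reflection meets the mirror orthogonally.

The next proposition is the version for the hemisphere of the theorem of Chodosh-Gianocca \cite{CG}. The proof is an adaptation of their divergence-free tensor method, together with the radial graph argument of \cite{KM}. In this section we write $x=(x_0,x')\in\R\times\R^3$.

\begin{proposition}\label{prop:two}
Let $\si\subset\Sp^3$ be a closed embedded minimal surface of positive genus, invariant under the reflection in $\{x_0=0\}$. If $\si^+=\si\cap\{x_0\geq0\}$ has genus zero, then $\lambda_1(\si)=2$.
\end{proposition}

\begin{proof}
Let $N$ be the unit normal and $A$ the second fundamental form, so that $\Delta x=-2x$ and $\Delta N=-|A|^2N$. By Ros \cite{Ro}, every great sphere divides $\si$ into two connected pieces. If $N_0(p)=0$ at an interior point of $\si^+$, then $\langle x,N(p)\rangle$ is even, and its restriction to $\si^+$ contradicts (F1). Thus $N_0\neq0$ in the interior of $\si^+$. By the Hopf lemma, $A(\nu,\nu)\neq0$ along $\pa\si^+$, where $\nu$ is the conormal.

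In an orthonormal frame, $\det(x',\pa_1x',\pa_2x')=\pm N_0$. So $\varrho=|x'|$ is positive, and $\Pi=x'/\varrho:\si\to\Sp^2$ is a local diffeomorphism away from $\pa\si^+$. Along $\pa\si^+$ it is the inclusion, and it has a fold there since $A(\nu,\nu)\neq0$. To each boundary curve attach the disk that it bounds in $\Sp^2$ on the side not covered by the fold. This extends $\Pi|_{\si^+}$ to a local homeomorphism between spheres, so $\Pi|_{\si^+}$ is injective. Consequently, every smooth even function on $\si$ can be written as $F=\varrho\,f\circ\Pi$ with $f\in C^\infty(\Sp^2)$.

The equation $\Delta x'=-2x'$ says that $\Delta\varrho+2\varrho=\varrho|d\Pi|^2$ and that $\dv(\varrho^2\nabla\Pi)$ is parallel to $\Pi$. Let $T$ be the push-forward to $\Sp^2$ of $\varrho^2\sum_i\Pi_*e_i\otimes\Pi_*e_i\,dA_\si$. It is a nonnegative, divergence-free, tensor-valued measure, and
\[
\int_\si\big(|\nabla F|^2-2F^2\big)=\int_{\Sp^2}\big(T(df,df)-f^2\tr T\big).
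\]
We claim that the right-hand side is at least $-(\int f\tr T)^2/\int\tr T$. By averaging over small rotations and adding a small multiple of the metric, we may assume that $T$ is smooth and positive definite. Its cofactor tensor is then a positive Codazzi tensor, hence equal to $\nabla^2h+h\,g_{\Sp^2}$ for the support function $h$ of a convex body. In terms of mixed volumes, the claim reads
\[
\mathsf V(f,1,h)^2\geq\mathsf V(f,f,h)\,\mathsf V(1,1,h),
\]
which is Minkowski's quadratic inequality \cite{Sc}.

Thus the form $\int(|\nabla F|^2-2F^2)$ has index one on even functions. On odd functions it is nonnegative, since $x_0$ is a positive Dirichlet eigenfunction of $\si^+$ with eigenvalue $2$.
\end{proof}

\section{An index bound and local maximality}

In this section $x=(u,v)$ is a conformal first eigenmap. We do not assume that it is an embedding.

\begin{lemma}\label{lem:structure}
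The functions $v_1,v_2$ are positive in the interior of $D$, the functions $u_1,u_2$ are independent, and $x$ is a minimal immersion. If its unit normal is $N=(a,b)\in\R^2\times\R^2$, then $R=v_1b_2-v_2b_1$ does not vanish in the interior of $D$, and $u$ is a local diffeomorphism there.
\end{lemma}

\begin{proof}
At a vertex, $du=0$ and $dv_1\perp dv_2$ by symmetry, so conformality gives $|dv_1|=|dv_2|$. By the Hopf lemma on $M_k$, we have $dv_k\neq0$ on $\pa M_k$ unless $v_k\equiv0$. So if one $v_k$ vanishes identically, both do, and $x$ is a conformal map into a circle, hence constant. Therefore $v_k>0$ in the interior of $M_k$, and $dx\neq0$ on $\pa D$.

Suppose that $u_2\equiv0$ after a rotation. Then each side of $D$ is immersed in a half great circle, and joins the points $u_1=1$ and $u_1=-1$. So the signs of $u_1$ at the vertices alternate, which is impossible for a function with two nodal domains on a disk. Hence $u_1,u_2$ are independent. If $dx(p)=0$ at an interior point of $D$, a combination of $u_1,u_2$ vanishing at $p$ contradicts (F1).

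The normal $N$ is equivariant. If $b_k(p)=0$ at an interior point of $M_k$, then $\langle x,N(p)\rangle$ is a $\tau_k$-invariant first eigenfunction, and its restriction to $M_k$ contradicts (F1). So $b_k$ has a sign in $M_k$. Near a vertex, $(v_1,v_2)$ are coordinates and $b_k=-A_{kk}v_k+O(|v|^2)$. Here $A_{kk}\neq0$ by the Hopf lemma, and $A_{11}+A_{22}=0$. Thus $b_1$ and $b_2$ have opposite signs in $D$, and $R\neq0$. Finally, the Jacobian of $u$ is $\pm R$, because $x\wedge N$ is Hodge dual to the tangent plane.
\end{proof}

In the next proposition we use the induced metric, for which the second variation of area is
\[
Q(\zeta)=\int_M\big(|\nabla\zeta|^2-(|A|^2+2)\zeta^2\big).
\]

\begin{proposition}\label{prop:index}
There is a space $Z$ of smooth $G$-invariant functions, of dimension $2\gamma+1$, on which $Q$ is negative definite.
\end{proposition}

\begin{proof}
The map $a:M\to\R^2=\mathbb{C}$ is $G$-invariant and satisfies $\Delta a+|A|^2a=0$. Writing $a=\rho e^{i\varphi}$ away from its zeros, we get
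\begin{equation}\label{eq:polar}
\Delta\rho+|A|^2\rho=\rho|\nabla\varphi|^2,\qquad \dv(\rho^2\nabla\varphi)=0.
\end{equation}

\noindent{\bf Claim 1}: The zeros of $a$ in $D$ are interior points $p_1,\ldots,p_k$. In a conformal coordinate $\omega$ centered at $p_i$,
\begin{equation}\label{eq:zero}
a=du_{p_i}\big(\overline{c_i\omega^{m_i}}\big)+O(|\omega|^{m_i+1}),\qquad c_i\neq0,\qquad m_1+\dots+m_k=\gamma.
\end{equation}

At a vertex $|a|=1$. On an open side labelled $1$ we have $b_1=0$ and $v_2>0$, so $a=0$ would contradict $\langle x,N\rangle=0$; the other sides are similar. The form $A$ is the real part of a nonzero holomorphic quadratic differential. If this differential vanishes to order $m_i-1$ at $p_i$, the expansion follows by integrating $dN=-dx\circ A$.

To count the zeros, let $X=v_1\nabla v_2-v_2\nabla v_1$. This is the tangential part of the Killing field $(0,0,-v_2,v_1)$, whose normal part is $RN$. Hence $du(X)=-Ra$. By Lemma \ref{lem:structure}, the zeros of $X$ in the interior of $D$ are the $p_i$, with index $-m_i$. The field $X$ has index $1$ at each vertex and no zeros on the open sides. The Poincar\'e-Hopf theorem gives $n-4\sum m_i=2-2\gamma$, which proves the claim.

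\medskip
\noindent{\bf Claim 2}: There is a function $\beta$ on $D$ with $d\beta=\pm\rho^2\ast d\varphi$, which vanishes on $\pa D$, is positive inside, and has a strict local maximum at each $p_i$. Its other interior critical points are finitely many saddles, whose indices $-l_1,-l_2,\ldots$ satisfy $\sum l_j\leq k-1$.

\medskip
The smooth form $\ast(a_1da_2-a_2da_1)$ is closed by \eqref{eq:polar}, and its restriction to $\pa D$ is zero because $a$ satisfies the Neumann condition. So it has a primitive which vanishes on $\pa D$ and extends smoothly to $M$ by odd reflection. By \eqref{eq:zero}, the leading term of $\beta-\beta(p_i)$ is a nonzero multiple of $|\omega|^{2m_i}$, with a sign determined by the orientation of $du_{p_i}$. This sign is the same for all $i$, and we choose the sign of $\beta$ to make every $p_i$ a maximum. Away from the zeros of $a$ we have $\dv(\rho^{-2}\nabla\beta)=0$. Thus $\beta>0$ inside $D$, and all its other critical points on $M$ are isolated saddles. The vertices are among them. Therefore $2-2\gamma\leq4k-4\sum l_j-n$, as claimed.

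\medskip
The gradient lines of $\beta$ are the level curves of $\varphi$. By \eqref{eq:zero}, those which descend from $p_i$ are parametrized by $\varphi\in S_i=\R/2\pi m_i\mathbb{Z}$. Let
\[
\mathcal F_i=\mathrm{span}\{\cos(j\varphi/m_i),\ \sin(j\varphi/m_i);\ 0\leq j\leq m_i\}.
\]
This space has dimension $2m_i+1$, and $\int_{S_i}(F'^2-F^2)\,d\varphi\leq0$ for $F\in\mathcal F_i$.

Given $(F_1,\ldots,F_k)\in\bigoplus\mathcal F_i$, we define a function $f$ on $D\setminus\{p_1,\ldots,p_k\}$ as follows. Starting from a point, follow the gradient of $\beta$ upward, leaving any saddle along one of its ascending directions. The path ends at some $p_i$ with a parameter $\varphi\in S_i$, and we set $f=F_i(\varphi)$.

We require this value to be independent of the choices. A vertex has a single ascending direction in $D$, since $\beta>0$ inside. An interior saddle of index $-l$ has $l+1$ ascending directions. Treating the saddles in order of decreasing $\beta$, each one imposes at most $l$ new linear conditions. The admissible $(F_i)$ therefore form a space of dimension at least
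\[
\sum_{i=1}^k(2m_i+1)-(k-1)=2\gamma+1.
\]

For admissible $(F_i)$, the function $f$ is continuous, because limits of broken gradient lines are broken gradient lines. Off finitely many separatrices it has the form $F_i(\varphi)$, so $\rho f$ is Lipschitz. All but finitely many of the lines descending from $p_i$ reach $\pa D$, where $\beta=0$, and together these lines cover almost all of $D$. Since $\rho^2|\nabla\varphi|^2$ times the area form equals $|d\varphi\wedge d\beta|$, integration by parts and \eqref{eq:polar} give
\[
\int_D\big(|\nabla(\rho f)|^2-|A|^2\rho^2f^2\big)=\int_D\rho^2\big(|\nabla f|^2-|\nabla\varphi|^2f^2\big)
=\sum_{i=1}^k\beta(p_i)\int_{S_i}(F_i'^2-F_i^2)\,d\varphi\leq0 .
\]
Extending $\rho f$ evenly to $M$, we obtain $Q(\rho f)\leq-2\int_M\rho^2f^2$, which is negative unless all $F_i$ vanish. Approximating a basis in $H^1$ by smooth invariant functions gives $Z$.
\end{proof}

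We now trade these directions for moduli and center of mass, in the spirit of the comparisons of area and energy in \cite{EM,FS}. On $\cT\times\cV$, consider the weak distance
\[
d\big((s,V),(s',V')\big)=|s-s'|+\|V-V'\|_{H^{-2}(M)}.
\]

\begin{proposition}\label{prop:local}
Let $x$ be a conformal first eigenmap and $P_0=P(x)$. For every sufficiently small $r>0$,
\[
\inf\{J(P);\ d(P,P_0)=r\}>J(P_0).
\]
\end{proposition}

\begin{proof}
Write $P_0=(s_0,V_0)$ and $E_0=E(x,s_0)=1/J(P_0)$. For small $\zeta\in Z$, reparametrize the equivariant immersion $(x+\zeta N)/\sqrt{1+\zeta^2}$ to obtain a conformal map $X_\zeta:(M,h_{s(\zeta)})\to\Sp^3$. It depends smoothly on $\zeta$, and $X_0=x$. Its energy is twice its area, so Proposition \ref{prop:index} gives $c>0$ with
\begin{equation}\label{eq:drop}
E(X_\zeta,s(\zeta))\leq E_0-c|\zeta|^2.
\end{equation}
For $V\in\cV$ the $v$-components of $\int VX_\zeta\,dA$ vanish by symmetry, so we may define
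\[
\Psi_V(\zeta)=\Big(s(\zeta),\int_M VX_\zeta\,dA\Big)\in\R^{2\gamma-1}\times\R^2 .
\]

Suppose $\zeta\neq0$ lies in the kernel of $d\Psi_{V_0}(0)$. Then $s(t\zeta)-s_0$ and $\int V_0X_{t\zeta}\,dA$ are $O(t^2)$. Since $x$ is conformal, $\pa_sE(x,s_0)=0$. Hence, by \eqref{eq:J},
\[
E(X_{t\zeta},s(t\zeta))=E(X_{t\zeta},s_0)+O(t^3)\geq E_0\Big(1-\Big|\int_M V_0X_{t\zeta}\,dA\Big|^2\Big)+O(t^3)=E_0+O(t^3),
\]
contradicting \eqref{eq:drop}. As $\dim Z=2\gamma+1$, the map $\Psi_{V_0}$ is a diffeomorphism near $0$.

On a small ball in $Z$, we have $\Psi_V\to\Psi_{V_0}$ uniformly as $V\to V_0$ in $H^{-2}$. By degree theory, there is $r_0>0$ such that for each $P=(s,V)$ with $d(P,P_0)\leq r_0$, some $\zeta$ in this ball satisfies $\Psi_V(\zeta)=(s,0)$. Using the components of $X_\zeta$ in \eqref{eq:J}, we get
\begin{equation}\label{eq:test}
1\leq J(P)\,E(X_\zeta,s)\leq J(P)\,(E_0-c|\zeta|^2).
\end{equation}
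In particular $J(P)\geq J(P_0)$.

It remains to show that if $d(P_m,P_0)\leq r_0$ and $J_m=J(P_m)\to J(P_0)$, then $d(P_m,P_0)\to0$. Write $P_m=(s_m,V_m)$ and let $X_m=X_{\zeta_m}$ be the corresponding maps. By \eqref{eq:test}, $\zeta_m\to0$, so $s_m\to s_0$ and $X_m\to x$ smoothly. The quadratic form
\[
q_m(Y)=J_mE(Y,s_m)-\int_M V_m|Y|^2\,dA+\Big|\int_M V_mY\,dA\Big|^2
\]
is nonnegative, and $q_m(X_m)\to0$. Since $H^2$ is an algebra, $q_m(\chi X_m)\leq C\|\chi\|^2_{H^2}$. The Cauchy-Schwarz inequality now gives
\[
\Big|\int_M\chi\,\big(J_m|dX_m|^2-V_m\big)\,dA\Big|=|q_m(X_m,\chi X_m)|\leq o(1)\|\chi\|_{H^2}.
\]
Thus $V_m\to V_0$ in $H^{-2}$.
\end{proof}

\section{Compactness of first eigenmaps}

The following inequality is the obstruction to both concentration and degeneration.

\begin{lemma}\label{lem:mass}
Let $w_1<\dots<w_{2k+1}$, $k\geq1$. Let $v_1,v_2\geq0$ be harmonic in the upper half-plane, locally of finite energy up to $\R$, and not both zero. On the intervals of $\R\setminus\{w_j\}$, suppose that $v_1$ satisfies the Dirichlet and Neumann conditions alternately, and that $v_2$ satisfies the opposite ones. Let $\alpha_j$ be the residue of $4\,v_z\cdot v_z$ at $w_j$. If $\sum\alpha_j=0$, then $\sum w_j\alpha_j>0$.
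\end{lemma}

\begin{proof}
Put $p(z)=\prod(z-w_j)$, and say that $v_1$ satisfies the Neumann condition on $(w_{2k+1},\infty)$. By reflection, each $v_i$ extends to a harmonic function on the affine curve $y^2=p(z)$, odd in $y$. Near the point at infinity it is nonnegative on a half-disk and vanishes on its diameter, so it has at most a simple pole. Hence $\pa_zv_i$ is a polynomial of degree at most $k$ divided by $y$.

The function $v_i$ vanishes at both ends of each of its $k$ bounded Neumann intervals, so this polynomial has a root in each of them. Therefore
\[
4\,v_z\cdot v_z=\frac{t_1\prod_{i=1}^k(z-a_i)^2-t_2\prod_{i=1}^k(z-b_i)^2}{p(z)},\qquad w_{2i-1}<a_i<w_{2i}<b_i<w_{2i+1},
\]
where $t_1,t_2\geq0$ are not both zero. Expanding at infinity, $\sum\alpha_j=t_1-t_2$. If this vanishes, then $\sum w_j\alpha_j=2t_1\sum(b_i-a_i)>0$.
\end{proof}

We first apply it to the Ginzburg-Landau equation, which was brought into eigenvalue optimization by Karpukhin-Stern \cite{KS}. In this section we pass to subsequences freely and often omit the index $m$.

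\begin{proposition}\label{prop:GL}
Let $s_m\to s$ in $\cT$ and $\eta_m\to0$. Let $x_m:(M,h_{s_m})\to\R^4$ be smooth equivariant solutions of
\begin{equation}\label{eq:GL}
-\Delta x=Ux,\qquad U=\eta^{-2}(1-|x|^2)>0,
\end{equation}
with $v_1,v_2\geq0$ on $D$. Suppose that the least positive eigenvalue of $-\Delta f=\lambda U_mf$ is $1$, and that $\int U_m\,dA\geq c>0$. Then a subsequence converges in $C^1$ to a first eigenmap $x$ for $s$, and $U_m\to|dx|^2$ uniformly.
\end{proposition}

\begin{proof}
By (F2), $U_m\,dA$ converges to a finite nonzero measure $\mu$. Let $W=\eta^2U^2/4$ be the potential energy density. We have $W\leq U/4$, $\int(1-|x|^2)\,dA\to0$, and
\begin{equation}\label{eq:U}
-\tfrac12\eta^2\Delta U+|x|^2U=|dx|^2 .
\end{equation}
So any weak limit of $(\frac12|dx|^2+W)\,dA$ is at most $\mu$.

Near a point which is not an atom of $\mu$, the small energy estimate of Chen-Struwe \cite{CS} bounds $|dx|^2+W$ uniformly. There $|x|\to1$, and the maximum principle applied to \eqref{eq:U} bounds $U$ on a smaller disk. Thus $x$ is bounded in $C^{1,1/2}$. The maximum principle then gives $U=|dx|^2/|x|^2+O(\eta^{1/2})$, and gradient estimates on disks of radius $\eta$ give $|\nabla U|=O(\eta^{-1/2})$. Hence $U$ is locally bounded in $C^{0,1/2}$. If $\mu$ has no atoms, the proposition follows.

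Suppose that $\mu$ has an atom. By (F2), applied to logarithmic cutoff functions, $\mu$ is supported at that one point. It is then fixed by $G$, so it is a vertex, which we place at $w_n=\infty$. Away from it, $U\to0$ and $W=o(\eta^2)$ locally in $C^{0,1/4}(M)$. On the other hand, the Cauchy-Schwarz inequality gives
\[
e:=\int_SW\,dA\geq c\,\eta^2 .
\]

Write $dA=\omega\,d^2z$ on $S$. By \eqref{eq:GL}, $\pa_{\bar z}H=2\omega\,\pa_zW$ off the vertices, and $H=O(|z|^{-3})$ at infinity. For $Y=1$ and $Y=z$, Stokes' theorem gives
\[
\pi\sum_{j<n}\alpha_jY(w_j)=-2\int_{\mathbb{C}}Y\omega\,\pa_zW\,d^2z .
\]
We integrate by parts using a partition of unity. Near a finite vertex we first replace $W$ by $W-W(w_j)$. Since $|\pa_z(Y\omega)|\leq C|z-w_j|^{-2}$, the H\"older estimate shows that any bounded region contributes $o(\eta^2)$. At infinity, $z\,\pa_z\log\omega\to-3/2$, so $\pa_z(Y\omega)/\omega$ tends to $0$ for $Y=1$ and to $-1/2$ for $Y=z$. We obtain
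\begin{equation}\label{eq:poh}
\sum_{j<n}\alpha_j=o(e),\qquad \pi\sum_{j<n}w_j\alpha_j=-e+o(e).
\end{equation}

In particular $v\not\equiv0$. Let $\sigma>0$ be the value of $|v|$ at $z=i$. By the interior and boundary Harnack inequalities on $M_1$ and $M_2$, the maps $v/\sigma$ converge in $C^1$, locally on $M\setminus\{w_n\}$, to a pair as in Lemma \ref{lem:mass} with $k=\gamma$. Its residues are the limits of $\alpha_j/\sigma^2$. By \eqref{eq:poh}, $e/\sigma^2$ is bounded, and the limit has $\sum\alpha_j=0$ and $\sum w_j\alpha_j\leq0$. This contradicts Lemma \ref{lem:mass}.
\end{proof}

To control the conformal class we use the M\"obius invariant function
\begin{equation}\label{eq:psi}
\psi(s)=\sum_{j\in\mathbb{Z}/n\mathbb{Z}}\big(\log|w_{j+2}-w_j|-\log|w_{j+1}-w_j|\big),
\end{equation}
where terms involving a vertex at infinity are omitted. If $w_n=\infty$ and $d_j=w_{j+1}-w_j$, then
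\[
e^{\psi}=\frac{(d_1+\dots+d_{n-2})\prod_{j=1}^{n-3}(d_j+d_{j+1})}{d_1\cdots d_{n-2}}\geq\frac{\max d_j}{\min d_j}.
\]
For the inequality, pair the largest gap with the first factor, and each other gap with the factor that joins it to its neighbor on the side of the largest. So $\psi$ is nonnegative and proper on $\cT$.

\begin{proposition}\label{prop:deg}
Let $x_m$ be first eigenmaps for $s_m$, with $E(x_m,s_m)\geq c>0$ and
\begin{equation}\label{eq:crit}
\pa_sE(x_m,s_m)=\eps_m\,d\psi(s_m),\qquad 0\leq\eps_m\to0 .
\end{equation}
Then, along a subsequence, $s_m$ converges in $\cT$ and $x_m$ converges smoothly to a conformal first eigenmap.
\end{proposition}

\begin{proof}
By \eqref{eq:res}, condition \eqref{eq:crit} says that $4\pi\alpha_j=\eps\,\pa\psi/\pa w_j$. Equivalently,
\begin{equation}\label{eq:hopf}
H=\frac{\eps}{4\pi}\sum_j\left(\frac{1}{(z-w_j)(z-w_{j+2})}-\frac{1}{(z-w_j)(z-w_{j+1})}\right).
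\end{equation}

Identify $D$ conformally with the unit disk so that the energy measure of $x_m$ has its center of mass at the origin. These measures converge to a measure $\mu$, and the vertices converge as well. By (F2), $\mu$ has no atom: an atom would carry all the mass, so it would lie at the origin, and it would have four copies in $M$. The small energy estimate of Sacks-Uhlenbeck \cite{SU} gives smooth convergence to a nonconstant harmonic map $x_\infty$ away from the limits of the vertices. By \eqref{eq:hopf}, $x_\infty$ is conformal. If the vertices have distinct limits, then $s_m$ converges, the same estimate applies on all of $M$, and we are done. We assume that two vertices have the same limit and seek a contradiction.

\medskip
\noindent{\bf Claim 1}: There are at least two limit points, and both $v$-components of $x_\infty$ are positive in the interior of $D$.

\medskip
Suppose that every limit point attracts an even number of vertices. Then all sides with one of the two labels, say $1$, shrink to points. Take a logarithmic cutoff function vanishing near these points, and extend it to $M_1$ by reflection and to $M$ by zero. This function and its image under $\tau_1$ contradict (F2). So some limit point attracts an odd number of vertices, and since $n$ is even there are at least two such points. At one of them, $x_\infty$ extends by reflection and removal of singularities \cite{SU} to a smooth equivariant map on a branched double cover. The first paragraph of the proof of Lemma \ref{lem:structure} now applies and proves the claim.

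\medskip
Return to half-plane coordinates, chosen so that they converge as $m\to\infty$. Place at $0$ one of the two closest vertices, and at $\infty$ a vertex with a different limit. Put
\[
\cE(r)=\int_{D\cap\{|z|\leq r\}}|dx_m|^2 .
\]
After a fixed dilation, all vertices in $\{|z|\leq4\}$ tend to $0$, and $\cE(4)$ is as small as we wish for large $m$.

Let $w_j$ be a vertex tending to $0$. We may assume that all ratios of distances between vertices converge in $[0,\infty]$. The range $(0,1]$ of radii about $w_j$ then splits into a bounded number of intervals of three kinds:
\begin{itemize}
\item an initial interval, ending at half the distance to the nearest other vertex;
\item intervals whose endpoints have bounded ratio;
\item \emph{necks} $[r_-,r_+]$, with $r_+/r_-\to\infty$ and no vertex at a distance in $[r_-/2,2r_+]$.
\end{itemize}
A neck encloses a set $I$ of consecutive vertices, with $2\leq|I|\leq n-1$. We call it \emph{odd} or \emph{even} according to $|I|$.

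If $|I|\leq n-2$, then $I$ contains $|I|-2$ of the pairs that enter \eqref{eq:psi} with a plus sign, and $|I|-1$ of those that enter with a minus sign. Hence
\begin{equation}\label{eq:moments}
\sum_{i\in I}\alpha_i=O(\eps/r_+),\qquad \sum_{i\in I}(w_i-w_j)\alpha_i=-\frac{\eps}{4\pi}\big(1+o(1)\big).
\end{equation}
If $|I|=n-1$, both sums vanish, since $\psi$ is invariant under affine maps.

\medskip
\noindent{\bf Claim 2}: For $r\leq1$ and large $m$, we have $|x(z)-x(0)|\leq C\,\cE(4r)^{1/2}$ whenever $|z|\leq r$. The constant does not depend on the fixed dilation.

\medskip
On a neck write $z=w_j+e^{t+i\theta}$. By \eqref{eq:res} and \eqref{eq:moments},
\[
\int_0^\pi\big(|x_t|^2-|x_\theta|^2\big)\,d\theta=\pi\sum_{i\in I}(w_i-w_j)\alpha_i\leq0 .
\]
By reflection, $x$ is a harmonic map of small energy on a cylinder. For such maps, $\Theta(t)=\int|x_\theta|^2d\theta$ satisfies $\Theta''\geq c\,\Theta$ with $c>0$ (see \cite{Pa,Z}). So $\Theta$ decays exponentially from the ends, and by the last inequality the whole energy density does too. With the small energy estimate we get, for some $\nu>0$ and $r_-\leq|z-w_j|\leq r'\leq r_+$,
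\begin{equation}\label{eq:neck}
|z-w_j|\,|dx|\leq C\Big(\int_{D\cap\{|z-w_j|\leq2r'\}}|dx|^2\Big)^{1/2}\left[\Big(\frac{r_-}{|z-w_j|}\Big)^{\nu}+\Big(\frac{|z-w_j|}{r'}\Big)^{\nu}\right].
\end{equation}
On the other intervals we use the small energy estimate directly, working on $M$ for the initial one. It follows that, for $|w_j|\leq2r$, the image of the vertical segment from $w_j$ to $w_j+ir$ has length at most $C\,\cE(4r)^{1/2}$.

Given $z$, let $w_j$ be its nearest vertex. Join $z$ to the segment above $w_j$ by an arc centered at $w_j$, and join $w_j+ir$ horizontally to $ir$. The small energy estimate gives the same bound for the images of these two paths, which proves the claim.

\medskip
From now on we consider only necks about $0$. Let $p=(\bar u,0)\in\R^2\times\R^2$, where $\bar u$ is the mean of $u$ on $D\cap\{|z|=r\}$. Multiply $-\Delta x=|dx|^2x$ by $x-p$ and integrate over $D\cap\{|z|\leq r\}$. The boundary terms on $\R$ vanish. Since $v(0)=0$, Claim 2 gives
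\begin{equation}\label{eq:cacc}
\big(1-C\,\cE(4r)^{1/2}\big)\,\cE(r)\leq\int_0^\pi(x-p)\cdot x_t\,d\theta ,
\end{equation}
and we may assume that the factor in parentheses is at least $1/2$.

\medskip
\noindent{\bf Claim 3}: Suppose that $r\leq1$ lies beyond the initial interval and that every neck meeting $(r,1]$ is odd. Then $\cE(r)\leq Cr$, and $v_k(ir)\geq c\sqrt r$ for $k=1,2$.

\medskip
On an odd neck, each $v_k$ satisfies the Dirichlet condition at one end of $[0,\pi]$ and the Neumann condition at the other. So $\int|x-p|^2d\theta\leq4\int|x_\theta|^2d\theta$, and the right-hand side of \eqref{eq:cacc} is at most $\int(|x_t|^2+|x_\theta|^2)\,d\theta=r\cE'(r)$. Thus, on these necks,
\[
\frac{d\log\cE}{d\log r}\geq1-C\,\cE(4r)^{1/2}\geq\frac12 .
\]
The remaining intervals have bounded total logarithmic length. Integrating gives first $\cE(r)\leq Cr^{1/2}$, which makes the error term integrable, and then $\cE(r)\leq Cr$.

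For the lower bound, let $\phi$ be whichever of $\cos(\theta/2)$ and $\sin(\theta/2)$ satisfies the boundary conditions of $v_k$, and let $y(t)=\int_0^\pi v_k\phi\,d\theta>0$. As $v_k$ is superharmonic, $y''\leq y/4$. Comparison with a hyperbolic sine gives
\[
y(\log r)\geq c\,(r/r_+)^{1/2}\,y(\log r_+)\qquad\text{for }2r_-\leq r\leq r_+.
\]
Since $|z|^2|dx|^2$ is bounded on necks and near the imaginary axis, the interior and boundary Harnack inequalities show that $y(\log r)$ is comparable to $v_k(ir)$. They also control $v_k(ir)$ across intervals of bounded ratio. Finally, $v_k(i)\geq c$ by Claim 1.

\medskip
\noindent{\bf Claim 4}: All necks about $0$ are odd.

\medskip
Otherwise, let $[r_-,r_+]$ be the outermost even neck and $r=\sqrt{r_-r_+}$. By Claim 3, $\cE(4r_+)\leq Cr_+$. Then Claim 2, \eqref{eq:neck} and \eqref{eq:cacc} give $\cE(r)=o(r_+)$. By Claim 2 again, $|v(ir/4)|=o(\sqrt{r_+})$.

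On the other hand, one of the $v_k$ satisfies the Neumann condition on both sides of this neck. For it, $\int_0^\pi v_k\,d\theta$ is a positive concave function of $t$, so its value near the midpoint is at least a fixed fraction of its value at the outer end. By Claim 3 and the Harnack inequality, $v_k(ir/4)\geq c\sqrt{r_+}$, a contradiction.

\medskip
Finally, let $[r_-,r_+]$ be the innermost neck, and let $I$ be the set of vertices it encloses. By Claim 4, $|I|$ is odd and at least $3$. Since $0$ is one of the two closest vertices, the points $w_i/r_-$, $i\in I$, have distinct limits. By Claim 3, the maps $r_-^{-1/2}v(r_-z)$ have locally bounded energy and do not tend to zero, while the potentials in their equations tend to zero. They converge, smoothly on the double cover, to a pair as in Lemma \ref{lem:mass}.

This rescaling does not change the residues, so the $\alpha_i$, $i\in I$, converge to those of the limit. If $|I|\leq n-2$, the second formula in \eqref{eq:moments} gives $\eps\leq Cr_-$, and the first gives $\sum_I\alpha_i=O(r_-/r_+)\to0$. If $|I|=n-1$, both sums are zero. In either case the limit has $\sum\alpha_i=0$ and $\sum w_i\alpha_i\leq0$, which contradicts Lemma \ref{lem:mass}.
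\end{proof}

\section{A maximization problem}

We can now pass from local to global maximality.

\begin{theorem}\label{thm:min}
If $x$ is a conformal first eigenmap, then $P(x)$ is the unique minimizer of $J$ on $\cT\times\cV$.
\end{theorem}

\begin{proof}
Let $P_0=P(x)$, and suppose that $J(P_1)\leq J(P_0)$ for some $P_1\neq P_0$. Give $\cV$ the $L^2$ topology, and let $L$ be the infimum of $\max J$ over continuous paths from $P_0$ to $P_1$. By Proposition \ref{prop:local}, $L>J(P_0)$.

For $\eps,\delta>0$, define
\[
J_{\eps,\delta}(s,V)=J(s,V)+\eps\,\psi(s)+\delta\int_MV^2\,dA,
\]
and let $L_{\eps,\delta}$ be its mountain pass level between the same two points. Then $L_{\eps,\delta}\geq L$, and $L_{\eps,\delta}\to L$ as $\eps,\delta\to0$. For small $\eps,\delta$, this level exceeds the values of $J_{\eps,\delta}$ at $P_0$ and $P_1$.

\medskip
\noindent{\bf Claim 1}: There is a critical point $P_{\eps,\delta}$ of $J_{\eps,\delta}$, in the sense of Clarke, at level $L_{\eps,\delta}$. It is joined to $P_0$ by a path on which $J<L_{\eps,\delta}+\delta$.

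\medskip
The number $J$ is the largest eigenvalue of a compact self-adjoint operator on $H^1(M)/\R$ which depends smoothly on $(s,V)$. So $J$ is locally Lipschitz, and its generalized gradient consists of convex combinations of derivatives of the Rayleigh quotient at maximizers. Splitting the maximizers according to parity, we see that each element of $\pa J_{\eps,\delta}(s,V)$ has the form
\begin{equation}\label{eq:grad}
\big(-J\,\pa_sE(y,s)+\eps\,d\psi,\ \ |y|^2+2\delta V\ \text{modulo constants}\big).
\end{equation}
Here $y$ is vector-valued, each of its components is even or odd under each $\tau_k$, and
\[
-J\Delta y=Vy,\qquad \int_MVy\,dA=0,\qquad E(y,s)=1.
\]

Along a Palais-Smale sequence, $s$ stays in a compact set and $V$ is bounded in $L^2$. Then $|y|^2$ is bounded in $W^{1,3/2}$, hence precompact in $L^2$, and \eqref{eq:grad} shows that $V$ is precompact in $L^2$. So the Palais-Smale condition holds.

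Let $\mathcal O$ be the component of $\{J_{\eps,\delta}<L_{\eps,\delta}+\delta\}$ containing $P_0$ and $P_1$. Redefining $J_{\eps,\delta}$ to be $L_{\eps,\delta}+\delta$ outside $\mathcal O$ gives a locally Lipschitz function with the same mountain pass level, which satisfies the Palais-Smale condition near that level. The mountain pass theorem for such functions \cite{Cha} gives a critical point in $\mathcal O$, and the claim follows.

\medskip
\noindent{\bf Claim 2}: Letting first $\delta\to0$ and then $\eps\to0$ along suitable sequences, $P_{\eps,\delta}$ converges to $P(x')$ for some conformal first eigenmap $x'$, and $J(P(x'))=L$.

\medskip
At $P_{\eps,\delta}=(s,V)$ we have $|y|^2+2\delta V=\kappa$ for a constant $\kappa$, so $y$ and $V$ are smooth. Integrating against $V$ gives $\kappa=J+2\delta\int V^2\geq J$. The map $X=y/\sqrt\kappa$ satisfies
\[
-\Delta X=UX,\qquad U=\frac VJ=\frac{1-|X|^2}{\eta^2},\qquad \eta^2=\frac{2\delta J}{\kappa}\leq2\delta,\qquad \pa_sE(X,s)=\frac{\eps}{J\kappa}\,d\psi .
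\]
The maximum principle gives $|X|\leq1$, and then $U>0$ since $U\not\equiv0$. By the definition of $J$, the least positive eigenvalue of $-\Delta f=\lambda Uf$ is $1$. By Lemma \ref{lem:space}, after an orthogonal change of its components, $X$ is an equivariant map into $\R^4$ with $v_1,v_2\geq0$ on $D$. Moreover, $\int U\,dA=1/J$ is at least $1/L_{\eps,\delta}$, and it is bounded above by (F2). In particular, $0<\eps/(J\kappa)\leq C\eps$.

For fixed $\eps$, the point $s$ stays in a compact set. As $\delta\to0$, Proposition \ref{prop:GL} yields a first eigenmap with $\pa_sE=\eps'd\psi$ and $0\leq\eps'\leq C\eps$. Since $V$ converges uniformly, $\delta\int V^2\to0$. As $\eps\to0$, Proposition \ref{prop:deg} yields a conformal first eigenmap $x'$. Since $s$ converges, $\eps\psi(s)\to0$. This proves the claim.

\medskip
The point $P_2=P(x')$ differs from $P_0$, because $J(P_2)=L>J(P_0)$. By the two claims, there are paths from $P_0$ to points arbitrarily close to $P_2$ on which $J\leq J(P_2)+o(1)$. For a small fixed $r$, these paths cross the sphere $\{d(\cdot,P_2)=r\}$. This contradicts Proposition \ref{prop:local}, applied to $x'$.
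\end{proof}

\begin{lemma}\label{lem:embed}
Every surface $\si$ as in Theorem B is, up to congruence, the image of a conformal first eigenmap which is an embedding.
\end{lemma}

\begin{proof}
We may assume that the reflections are $\tau_1$ and $\tau_2$. The piece $\si\cap\{v_1,v_2\geq0\}$ is homeomorphic to $\si/G$, so it is connected, and it has $n$ right-angled corners. Its Euler characteristic $\chi$ satisfies $4\chi-n=2-2\gamma$, so it is a disk. Hence $\si$ is the image of an equivariant conformal embedding of some $(M,h_s)$. The half $\si\cap\{v_1\geq0\}$ is a copy of $M_1$ and has genus zero, so $\lambda_1(\si)=2$ by Proposition \ref{prop:two}.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{lem:embed}, $\xi_{\gamma,1}$ is parametrized by a conformal first eigenmap $x$, and $1/J(P(x))=2|\xi_{\gamma,1}|$. After scaling and an equivariant diffeomorphism, $g=Vh_s$ with $(s,V)\in\cT\times\cV$. Then $\lambda_1(g)|M|_g=1/J(s,V)$. Theorem \ref{thm:min} gives the inequality, and shows that equality holds only for $(s,V)=P(x)$.
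\end{proof}

\section{Uniqueness of the Lawson surfaces}

We are ready to prove the two uniqueness results of the introduction.

\begin{proof}[Proof of Theorem B]
Let $x=(u,v)$ and $x'=(u',v')$ be conformal first eigenmaps parametrizing $\xi_{\gamma,1}$ and $\si$. By Theorem \ref{thm:min}, $P(x)=P(x')$. So the two maps induce the same metric on $M$, and their components lie in the same first eigenspace. By Lemmas \ref{lem:space} and \ref{lem:structure}, $v_k'=c_kv_k$ and $u'=Bu$, for constants $c_k>0$ and a $2\times2$ matrix $B$. At a vertex $|dv_k|=|dv_k'|=1$, so $v'=v$. Then $|Bu|=|u|$ on the image of $u$, which has nonempty interior. Thus $B$ is orthogonal, and $\si$ is congruent to $\xi_{\gamma,1}$ by an isometry that fixes $v$.
\end{proof}

\begin{proof}[Proof of Theorem C]
If a closed embedded surface of genus two is invariant under a reflection, each half is connected and has Euler characteristic $-1$. So it has one or three boundary curves, and in the second case it is a pair of pants. By Schwarz reflection, it therefore suffices to consider a closed embedded minimal surface $\si$, invariant under $\tau_1$, such that $\si^+=\si\cap\{v_1\geq0\}$ is a pair of pants.

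By Proposition \ref{prop:two}, $\lambda_1(\si)=2$. Montiel-Ros \cite{MR} proved that a conformal class on a closed surface of positive genus contains at most one metric induced by a minimal immersion into a unit sphere by first eigenfunctions. Hence every conformal automorphism of $\si$ is an isometry.

In its hyperbolic metric, $\si^+$ is the union of two congruent right-angled hexagons. They are exchanged by an anticonformal involution, which extends to $\si$ and commutes with $\tau_1$. Its composition $\iota$ with $\tau_1$ is a conformal involution with six fixed points, all on $\pa\si^+$. So $\iota$ is the hyperelliptic involution. In genus two this involution fixes every holomorphic quadratic differential, so $\iota$ preserves the second fundamental form as well as the metric. By Bonnet's theorem, $\iota$ is the restriction of some $O\in SO(4)$.

At a fixed point $p$ of $\iota$, the map $O$ fixes $p$ and $N(p)$, and acts as $-1$ on $T_p\si$. This plane contains the $v_1$-axis, because $\si$ meets the mirror orthogonally. After a rotation fixing that axis, $O=\tau_1\tau_2$. Thus $\si$ is $G$-invariant, and it meets $\{v=0\}$ exactly at the six fixed points of $\iota$. By Theorem B and its proof, an isometry fixing $v$ carries $\si$ to $\xi_{2,1}$, and hence $\si^+$ to $\xi_{2,1}\cap\{v_1\geq0\}$.
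\end{proof}

\begin{remark}
A closed embedded minimal surface of genus two which is invariant under any two distinct commuting reflections is congruent to $\xi_{2,1}$. Indeed, the Euler characteristic count in Lemma \ref{lem:embed} shows that its quarter is either a disk with six corners or an annulus with two. In the second case, one boundary circle of the annulus has no corners and lies in a single mirror, which then meets the surface in more than one curve. So Theorem C applies in both cases.
\end{remark}

\end{document}
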